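# The stable manifold and late time tails of the 3-dimensional catenoid for the hyperbolic vanishing mean curvature equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oh and Shahshahani proved that the 3-dimensional catenoid in $\mathbb R^{1+4}$ is asymptotically stable, up to translation and boost, for a codimension one set of initial data, with decay rate $t^{-5/4+}$. We show that the stable data form a smooth hypersurface, and that all other nearby data are ejected from a fixed neighborhood of the family of catenoids. The stable solutions converge to a single boosted and translated catenoid at the rate $r^{-1}\langle t-r\rangle^{-3}$, and this rate is optimal. We compute the leading terms near the neck and at null infinity from the momentum and the energy carried off by radiation.

## 1. Introduction

The catenoid is the basic non-flat stationary solution of the hyperbolic vanishing mean curvature (HVMC) equation. Its codimension one stability in dimension three was proved in [OS]. That theorem leaves open whether the stable set is unique, whether it is a manifold, and how fast the solutions actually converge. We answer these three questions. The proof is independent of the nonlinear analysis of [OS], from which we quote one linear estimate.

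### 1.1. Stability problems for the hyperbolic vanishing mean curvature equation

Let $(X^0,X',X^4)$ be coordinates on Minkowski space $(\mathbb R^{1+4},\boldsymbol\eta)$. A timelike embedding $\Phi$ of a 4-manifold solves the HVMC equation if $\Box_{\Phi^*\boldsymbol\eta}\Phi=0$. Minimal hypersurfaces of $\mathbb R^4$ give stationary solutions.

Hyperplanes are stable [B, Li]. The study of the catenoid began in [KL]. Donninger, Krieger, Szeftel and Wong [DKSW] constructed a Lipschitz stable manifold for the 2-dimensional catenoid within a symmetry class. Without symmetry, codimension one stability was proved by Lührmann, Oh and Shahshahani [LOS] in dimensions $n\ge5$, in [OS] for $n=3$, and by Tang [T] for $n=4$. These three works select the stable data by a topological shooting argument, which gives neither uniqueness nor regularity.

### 1.2. The Riemannian catenoid

Let $r(s)$ be the even solution of $r''=2r^{-5}$ with $r(0)=1$, so that $r'^2=1-r^{-4}$. The catenoid $\underline{\mathcal C}$ and its unit normal are
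$$F(s,\omega)=\Big(r\omega,\int_0^s r^{-2}\Big),\qquad \nu=(r^{-2}\omega,-r'),\qquad (s,\omega)\in\mathbb R\times\mathbb S^2 .$$
The induced metric is $ds^2+r^2d\omega^2$. The two ends are the graphs $|X^4|=Q(|X'|)$, where
$$Q(r)=S-r^{-1}+O(r^{-5}),\qquad S=\int_0^\infty r^{-2}ds .$$

The stability operator $\Delta+6r^{-6}$ has exactly one positive eigenvalue $\mu^2$. Its normalized eigenfunction $\varphi_\mu$ is positive, radial and exponentially decaying. The kernel is spanned by $\nu^i=\omega^i/r^2$, $i=1,2,3$. See [OS, §1.2].

Put $\mathcal C=\mathbb R\times\underline{\mathcal C}$. For $q=(x_0,\ell)\in\mathbb R^3\times\mathbb R^3$, let $\Lambda_q$ be the boost with velocity $\ell$ in the $X'$ directions, followed by the translation by $x_0$. The *waist* of a hypersurface at time $T$ is its intersection with $\{X^0=T,\ X^4=0\}$. The waist of every $\Lambda_q\mathcal C$ has diameter exactly 2.

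### 1.3. First statement of the main theorem

**Theorem 1.1.** *Among small smooth perturbations of the catenoid data supported in a fixed compact set, those whose solutions stay close to the family $\{\Lambda_q\mathcal C\}$ for all future times form a smooth hypersurface $\mathcal W$. Each such solution converges to one $\Lambda_q\mathcal C$, with $q$ depending smoothly on the data. Near the neck the distance is $O(t^{-3})$, and it is comparable to $t^{-3}$ for an open dense subset of $\mathcal W$.*

### 1.4. Overall scheme and main difficulties

The zero modes $\nu^i$ cost two powers of time decay, and the quasilinear terms lose derivatives at the trapped neck. We proceed as follows.

1. *Final rest frame.* We use no time dependent modulation. The limiting catenoid is fixed as $\mathcal C$, and the parameter $q$ acts on the data.
2. *Profile.* A cutoff adapted to the Huygens principle joins the initial catenoid to $\mathcal C$ with an error $O(r^{-5})$. The nonlinearity has the same size near null infinity.
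3. *Linear decay.* We prove sharp pointwise estimates on $\mathcal C$, with a fixed loss of derivatives, for sources satisfying seven orthogonality conditions.
4. *Iteration.* The Nash–Moser theorem solves the equation up to seven obstructions. These are removed by choosing $q$ and the unstable component of the data.
5. *Tail.* The $r^{-5}$ part of the nonlinearity scatters back and accelerates the neck by a multiple of $t^{-5}$. This displaces the neck by a multiple of $t^{-3}$.

### 1.5. Second statement of the main theorem

Fix $R>0$. Let $N$ be a rotation equivariant vector field along $\underline{\mathcal C}$ with $N\cdot\nu=1$, equal to $\nu$ for $|s|\le R+1$ and to $-\partial_{X^4}/r'$ for $|s|\ge R+2$. The *graph* of $\psi(t,s,\omega)$ is the image of $(t,F+\psi N)$.

Let $\mathscr D$ be the Fréchet space of smooth pairs $d=(\psi_0,\psi_1)$ supported in $|s|\le R$. We regard these as Cauchy data $(\psi,\partial_t\psi)|_{t=0}$. Put
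$$\mathsf a(d)=\langle\mu\psi_0+\psi_1,\varphi_\mu\rangle_{L^2(\underline{\mathcal C})},\qquad \mathscr B=\{d\in\mathscr D:\ \mathsf a(d)=0,\ \|d\|_{H^M}<\epsilon\},$$
and fix a radial $\mathbf e\in\mathscr D$ with $\mathsf a(\mathbf e)=1$. Below, $\partial^k$ denotes a product of $k$ factors among $\partial_t$, $\partial_s$ and the rotations $\Omega$.

**Theorem 1.2.** *There are $M\in\mathbb N$ and $\delta>0$ such that the following holds for all small $\epsilon>0$. There are $C^\infty$ maps $b_0:\mathscr B\to(-\epsilon,\epsilon)$ and $q:\mathscr B\to\mathbb R^6$, with $|b_0(d)|\lesssim\|d\|_{H^M}^2$ and $|q(d)|\lesssim\|d\|_{H^M}$, having these properties.*

**(1) Decay.** *The solution with data $d+b_0(d)\mathbf e$ is global to the future. Its image under $\Lambda_{q(d)}^{-1}$ is, for $t\ge0$, the graph of a function $\psi$ with*
$$|\partial^k\psi|\le C_k(d)\,r^{-1}\langle (t-r)_+\rangle^{-3}\quad\text{for all }k.\tag{1.1}$$
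*Here $C_k(d)\lesssim\|d\|_{H^M}$ for $k\le10$. In particular the waist has diameter $2+O(\epsilon)$ at all future times.*

**(2) Tails.** *The radiation fields $\Psi_\pm(u,\omega)=\lim_{s\to\pm\infty}r\psi(u+r,s,\omega)$ exist. Set*
$$E_\pm=\int(1+\Psi_\pm)|\partial_u\Psi_\pm|^2du\,d\omega,\qquad \Pi=\sum_\pm\int(1+\Psi_\pm)|\partial_u\Psi_\pm|^2\,\omega\,du\,d\omega .$$
*Then, locally uniformly in $(s,\omega)$,*
$$\lim_{t\to\infty}t^3\psi=\frac{\Pi\cdot\omega}{\pi S\,r^2},\qquad\text{and}\qquad \lim_{u\to\infty}u^3\int_{\mathbb S^2}\Psi_\pm\,d\omega=-\frac83E_\pm .\tag{1.2}$$
*The vector $\Pi$ is nonzero on an open dense subset of $\mathscr B$, and $E_\pm>0$ unless $\Psi_\pm\equiv0$.*

**(3) Ejection.** *Let $|b|<\epsilon$ and $b\ne b_0(d)$. At some time $T\simeq\log(1/|b-b_0(d)|)$, the development of $d+b\mathbf e$ has a waist of diameter at least $2+\delta$ if $b>b_0(d)$, and at most $2-\delta$ if $b<b_0(d)$.*

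Theorem 1.1 follows with $\mathcal W=\{d+b_0(d)\mathbf e:d\in\mathscr B\}$.

**Remark 1.3.** The main theorem of [OS] concerns the same class of data. It gives $\|\psi\|_{L^\infty}\lesssim\epsilon\sigma^{-5/4+}$ on hyperboloidal leaves $\Sigma_\sigma$, relative to a moving catenoid whose parameters satisfy $|\dot\ell|+|\dot\xi-\ell|\lesssim\epsilon\sigma^{-9/4+}$. Estimate (1.1) gives $\epsilon\sigma^{-3}$ relative to a fixed catenoid. It is also faster than the rate $\sigma^{-2+}$ that [OS] expect their method to reach for the leading part of their decomposition.

**Remark 1.4.** By (1.2), the exponent 3 is optimal for every solution that radiates. Near the neck, the leading term is a translation of $\mathcal C$ by $\Pi/(\pi St^3)$. We do not track $M$, treat noncompactly supported data, or describe solutions after ejection.

### 1.6. Further discussions

Solving for final state parameters inside a Nash–Moser scheme goes back to Hintz and Vasy [HV]. Hintz [H1, H2] has recently carried this out on asymptotically flat black holes with zero energy bound states.

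Alternating local energy decay with the flat fundamental solution is the strategy of [MTT]. The Darboux transform for the first harmonics of the catenoid is taken from [OS].

Nonlinear tails that dominate the linear ones were observed for the Skyrmion in [BCR]. Luk and Oh [LO] showed in great generality that tails are determined at null infinity. Their theorem assumes that the stationary operator is invertible, which fails here.

For stable manifolds and ejection in semilinear problems, see [KS, NS].

### 1.7. Outline of the paper

Section 2 contains preliminaries and Section 3 constructs the profile. Section 4 proves part (1) from two propositions, which are proved in Sections 5 and 6. Sections 7 and 8 prove parts (2) and (3). Appendix A collects computations on Minkowski space.

## 2. Preliminaries

### 2.1. Notation and conventions

Implicit constants may depend on $R$ and on the number of derivatives. We increase $M$ and decrease $\epsilon$ finitely many times. Outside Section 8, integrals are taken with respect to $dt\,ds\,d\omega$ or the relevant factors of it. A *forward solution* is one that vanishes for $t<0$.

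**Foliation.** Fix a smooth even function $h(s)$ with $h=0$ for $|s|\le R+10$, with $0\le h'<1$ for $s\ge0$, and with $h=\langle r\rangle-R_1$ for large $|s|$, where $R_1$ is a constant. Then $1-h'^2\simeq r^{-2}$ and $h''=O(r^{-3})$. Put
$$\tau=t-h(s),\qquad \mathcal D=\{\tau\ge0\},\qquad K=\partial_s+h'\partial_t .$$
On $\mathcal D$ we have $\langle t\rangle\simeq\langle\tau\rangle+r$. A function is *regular at infinity* if, on each end, it is smooth in $(\tau,1/r,\omega)$ up to $1/r=0$.

**Vector fields.** We take $\partial\in\{\partial_t,K,\Omega\}$, which is equivalent to the convention of Theorem 1.2, and $Z\in\{\partial_t,rK,\Omega\}$. We write $Z^{\le2}w$ for the list of $w$ and its $Z$-derivatives of order at most two.

**Weights.** Put
$$y_p=\langle t\rangle^{\frac12-p}r^{-\frac12}\langle\tau\rangle^{-\frac32},\qquad m_p=r\langle t\rangle^{-1}\langle\tau\rangle^{2-p}.$$
On $\mathcal D$, for $\frac72\le p\le4$,
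$$\langle\tau\rangle^{1-p}\lesssim m_p\lesssim1,\qquad r^2y_p\lesssim m_p,\qquad r^{-4}m_{7/2}^2\lesssim y_4=\langle t\rangle^{-1/2}y_{7/2}.\tag{2.1}$$
For every $p$, integration over the part of $\{t+h=\sigma\}$ inside $\mathcal D$ gives
$$\int y_p\,ds\lesssim\langle\sigma\rangle^{-p},\qquad \int y_p\,r^{-1}ds\lesssim\langle\sigma\rangle^{-p-1}.\tag{2.2}$$

**Spaces.** The space $Y_p$ consists of smooth functions supported in $\mathcal D$ for which all the norms $\sup y_p^{-1}|\partial^{\le k}g|$ are finite. We write $Y=Y_{7/2}$. The space $J$ consists of smooth vector valued functions on $\mathcal D$, with as many entries as $Z^{\le2}w$, for which all the norms $\sup m_{7/2}^{-1}|\partial^{\le k}\beta|$ are finite. Both families of norms are denoted by $\|\cdot\|_k$.

### 2.2. The equation

Let $w=r\psi$, and let $\mathcal E(w)$ be $r$ times the mean curvature of the graph of $\psi$. With the appropriate orientation, its linearization at $0$ is
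$$\begin{aligned}P&=-\partial_t^2+\partial_s^2+r^{-2}\Delta_\omega+4r^{-6}\\&=K^2-2h'K\partial_t-h''\partial_t-(1-h'^2)\partial_t^2+r^{-2}\Delta_\omega+4r^{-6}.\end{aligned}\tag{2.3}$$

**Lemma 2.1.** *We have $\mathcal E(w)=Pw-\mathcal N(w)$ with $\mathcal N(w)=r^{-4}n(s,\omega,Z^{\le2}w)$. The function $n$ is smooth when its last argument is small, vanishes there to second order, and is smooth in $1/r$ on each end. At $1/r=0$, when the entries containing $rK$ vanish,*
$$n=4(1+w)w_t^2+(2w+w^2)w_{tt}.$$

The proof is in Appendix A.1.

On spherical harmonics of degree $j$, the operator $P$ becomes
$$P_j=-\partial_t^2+\partial_s^2-j(j+1)r^{-2}+4r^{-6}.$$
With $D=r^{-1}\partial_s r$ and $D^*=-\partial_s+r'/r$,
$$P_1=-\partial_t^2-D^*D,\qquad DP_1=\tilde PD,\qquad \tilde P:=-\partial_t^2+\partial_s^2-2r^{-6}.\tag{2.4}$$
We let $\varphi$ be the multiple of $r\varphi_\mu$ that is normalized in $L^2(ds)$.

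### 2.3. Integrated local energy decay for the product catenoid

Fix a small $\alpha\in(0,\frac12]$. We quote the following consequence of [OS, Lemma 2.5]. Let $\psi$ be a forward solution of $(\Box_{\mathcal C}+6r^{-6})\psi=f$ without harmonics of degree one, and let $\mathbb P_c$ be the orthogonal projection away from $\varphi_\mu$. Then, in $L^2(\mathcal C)$,
$$\|r^{-\frac{1+\alpha}2}\partial_s\mathbb P_c\psi\|+\|s\,r^{-\frac{5+\alpha}2}\mathbb P_c\psi\|\lesssim\|r^{\frac{1+\alpha}2}\mathbb P_c(f,\partial_tf)\|.\tag{2.5}$$

**Lemma 2.2.** *Let $\mathsf P$ be $\tilde P$ or $P_j$ with $j\ne1$, and let $w$ be a forward solution of $\mathsf Pw=g$. If $\mathsf P=P_0$, assume that $\langle w(t),\varphi\rangle$ is bounded. Then, uniformly in $j$,*
$$\|r^{-\frac{3+\alpha}2}w\|_{L^2_{t,s}}\lesssim\|r^{\frac{1+\alpha}2}(g,\partial_tg)\|_{L^2_{t,s}}.$$

*Proof.* For $P_j$ we use (2.5), and remove the degeneracy at $s=0$ by the Poincaré inequality. When $j=0$, the remaining component $a=\langle w,\varphi\rangle$ solves $a''-\mu^2a=-\langle g,\varphi\rangle$. Being bounded, it equals
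$$a=\tfrac1{2\mu}e^{-\mu|\cdot|}*\langle g,\varphi\rangle,\tag{2.6}$$
which obeys the required estimate.

For $\tilde P$ we use the Jost solutions $e^{\pm i\lambda s}\mathsf m_\pm$ of the potential $2r^{-6}$, for $\operatorname{Im}\lambda\ge0$. By [DT, §2], $|\mathsf m_\pm|\lesssim1+\max(\mp s,0)$. Their Wronskian is continuous, is comparable to $|\lambda|$ at infinity, and vanishes only at eigenvalues or at a zero resonance. A positive potential has neither.

Hence the resolvent kernel at $(s,s')$ is $O(\langle s\rangle)$, uniformly in $\lambda$ and $s'$. Since $\|g\|_{L^1_s}\lesssim\|r^{(1+\alpha)/2}g\|_{L^2_s}$, Plancherel's theorem on the lines $\operatorname{Im}\lambda\downarrow0$ gives the claim. ∎

### 2.4. The Nash–Moser theorem

We use the following form, from [Ha, Theorems II.3.1.1 and III.1.1.1].

*Let $\mathcal F$ be a smooth tame map between tame Fréchet spaces. Suppose that its derivative is invertible at every point of an open set, and that the family of inverses is continuous and satisfies tame estimates. Then $\mathcal F$ has smooth local inverses there.*

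The spaces $Y_p$ and $J$ are tame. Indeed, after division by the weight and Seeley extension across $\tau=0$, they are tame direct summands of products of $C_b^\infty(\mathbb R^5)$. The latter is tame by the Littlewood–Paley decomposition.

## 3. Profile construction

For small $d\in\mathscr D$, the standard local theory gives a solution for $|t|\le6$ that depends smoothly on $d$. It agrees with $\mathcal C$ where $|s|>R+|t|$. Extend it by $\mathcal C$ to all of that region, and call the result $\mathcal M_d$.

For small $(d,q)$, the hypersurface $\Lambda_q^{-1}\mathcal M_d$ contains a graph $\psi_{d,q}$ over $\{t\ge-1,\ \tau\le5\}$, depending smoothly on $(d,q)$. On compact sets this follows from the inverse function theorem.

For large $r$, write $(t_q,x_q)=\Lambda_q(t,r\omega)$ and $r_q=|x_q|$. The function $t_q^2-r_q^2-(t^2-r^2)$ is affine in $(t,r\omega)$. Hence $r_q/r$ and $t_q-r_q$ are regular at infinity, smoothly in $q$. Far out, our region satisfies $|s|-|t|\ge R+5$, so for small $q$ it sees only the unperturbed catenoid. Thus
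$$\psi_{d,q}=|r'|\big(Q(r)-Q(r_q)\big)=r_q^{-1}-r^{-1}+r^{-5}\cdot(\text{regular at infinity}).\tag{3.1}$$

**Lemma 3.1.** *For small $(d,q)$ there is a function $A$ on $\{t\ge-1\}$, regular at infinity, with the following properties.*

1. *$A=r\psi_{d,q}$ for $\tau\le1$, and $A=0$ for $\tau\ge4$.*
2. *$r^4PA$ is regular at infinity, with boundary value $-\partial_t^2A$.*
3. *With $f_A=-\mathcal E(A)$, the map $(d,q)\mapsto(Z^{\le2}A,f_A)\in J\times Y_4$ is smooth and vanishes at the origin.*

*Proof.* Let $\chi=1$ on $(-\infty,2]$ and $\chi=0$ on $[3,\infty)$. Put $u_q=t_q-r_q+R_1$. Let $\zeta(s)$ equal one for large $|s|$ and be supported where $|u_0-\tau|\le\frac14$. Define
$$\frac Ar=\chi(\tau)\psi_{d,q}+\zeta\Big[\frac{\chi(u_q)-\chi(\tau)}{r_q}-\frac{\chi(u_0)-\chi(\tau)}{r}\Big].$$
For small $q$ the second term is supported in $1\le\tau\le4$, which gives the first property.

By (3.1), for large $r$,
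$$A/r=\chi(u_q)/r_q-\chi(u_0)/r+r^{-5}\cdot(\text{regular at infinity}).$$
The first two terms solve the flat wave equation exactly. So $r^5P_{\rm flat}A$ is regular at infinity, where $P_{\rm flat}=-\partial_t^2+\partial_r^2+r^{-2}\Delta_\omega$. Since
$$P-P_{\rm flat}=-r^{-4}\partial_r^2+2r^{-5}\partial_r+4r^{-6},$$
the second property follows. Finally, $f_A$ is supported in $1\le\tau\le4$, and $r^4f_A$ is regular at infinity by Lemma 2.1. This gives the third property. ∎

## 4. The iteration and the proof of the main theorem

Consider the seven solutions of $Pz=0$ given by
$$z_0=e^{-\mu t}\varphi,\qquad z_i=\omega^i/r,\qquad z_{3+i}=t\omega^i/r\qquad(i=1,2,3).$$
Put $c_i(g)=\int gz_i$. By (2.2) these functionals are bounded on $Y$. Fix $\eta_i\in C_c^\infty(\{\tau>0\})$ with $c_i(\eta_k)=\delta_{ik}$. Let $Gg$ be the forward solution of
$$Pw=g-\sum_ic_i(g)\eta_i .$$
It is supported in $\mathcal D$.

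**Proposition 4.1.** *There is $k_0$ such that, for $p\in\{\frac72,4\}$, $g\in Y_p$, $w=Gg$ and all $k$,*
$$\frac{|\partial^kw|}{\langle\tau\rangle^{1-p}}+\frac{r^2|\partial^kKw|+|\partial^kZ^{\le2}w|}{m_p}\lesssim\|g\|_{k+k_0}\quad\text{on }\mathcal D .$$

**Proposition 4.2.** *There is $k_1$ with the following property. Let $\beta\in J$ have small $\|\beta\|_{k_1}$, and put $B=r^{-4}\beta\cdot Z^{\le2}$. Then for each $f\in Y$ the equation $g-BGg=f$ has a unique solution $g\in Y$, and*
$$\|g\|_k\lesssim\|f\|_{k+k_1}+\|\beta\|_{k+k_1}\|f\|_{k_1}\quad\text{for all }k.$$

*Proof of Theorem 1.2(1).*

**Step 1: solving up to obstructions.** For $(\jmath,g)$ near zero in $J\times Y$, set
$$\mathcal Q(\jmath,g)=r^{-4}\big[n(\jmath+Z^{\le2}Gg)-n(\jmath)\big].$$
This vanishes to infinite order at $\tau=0$, and we extend it by zero. Since $n$ vanishes to second order, Proposition 4.1, (2.1) and the Moser estimates show that $\mathcal Q$ is a smooth tame map into $Y_4\subset Y$.

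Let $\mathcal F(\jmath,g)=(\jmath,g-\mathcal Q(\jmath,g))$. Its derivative is triangular. The diagonal entries are the identity and $I-BG$, with $\beta=n'(\jmath+Z^{\le2}Gg)\in J$. Proposition 4.2 gives tame inverses. They are continuous by the resolvent identity and the same estimates. Hence $\mathcal F$ has a smooth local inverse near zero.

Apply this inverse to $(Z^{\le2}A,f_A)$. We obtain $g=g(d,q)$, smooth in $(d,q)$ and vanishing at the origin, with
$$g=f_A+\mathcal Q(Z^{\le2}A,g)=\mathcal N(A+Gg)-PA .\tag{4.1}$$
The first equality shows that $g$ is smooth with values in $Y_4$. The second shows that
$$\mathcal E(A+Gg)=-\sum_ic_i(g)\eta_i .$$

**Step 2: removing the obstructions.** We solve $c(g(d+b\mathbf e,q))=0$ for $(b,q)\in\mathbb R^7$, given $d\in\ker\mathsf a$. Differentiate at the origin in a direction $(\dot d,\dot b,\dot q)$. By (4.1), $\dot g=-P\dot A$. For $\tau\le1$, the function $\dot A$ agrees with the linear solution
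$$\dot w=w_{\rm lin}-(\dot x_0+t\dot\ell)\cdot\omega/r,$$
where $w_{\rm lin}/r$ has data $\dot d+\dot b\mathbf e$.

Suppose that $c(\dot g)=0$. Then $P(\dot A+G\dot g)=0$, so $\dot w=\dot A+G\dot g$ by uniqueness. By Proposition 4.1, $\dot w$ decays on compact sets and $\langle\dot w,\varphi\rangle$ is bounded. The boundedness forces $\dot b=\mathsf a(\dot d+\dot b\mathbf e)=0$. If moreover $\dot d=0$, the decay forces $\dot q=0$.

Thus the derivative in $(b,q)$ is injective, hence invertible. The implicit function theorem in $\mathbb R^7$, with $d$ as a parameter, gives smooth maps $b_0(d)$ and $q(d)$. The same computation shows that $b_0'(0)=0$.

Each derivative of a smooth map is continuous at the origin. So each fixed seminorm of it is bounded by an $H^M$ norm, on an $H^M$ ball, for some $M$. This gives the stated bounds on $b_0$ and $q$. It also bounds any fixed number of norms of $A$ and $g$ by $C\|d\|_{H^M}$.

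**Step 3: conclusion.** With these parameters, $\psi=(A+Gg)/r$ solves the HVMC equation for $t\ge-1$. It agrees with $\psi_{d+b_0\mathbf e,q}$ for $\tau\le0$, hence for $\tau\le5$ by uniqueness. It therefore continues the solution with the prescribed data to all future times. Proposition 4.1 with $p=4$, together with (3.1), gives (1.1). ∎

## 5. Decay on the product catenoid

In this section we prove Proposition 4.1. Let $3<p\le6$. Let $\mathsf P=-\partial_t^2+\partial_s^2-V$ be one of the operators $P_j$ or $\tilde P$; for $\tilde P$, read $j=0$ in the formulas below. For a suitable constant $r_0$ we have $\varrho:=|s|+r_0=r+O(r^{-3})$. Hence, on each end,
$$V=j(j+1)\varrho^{-2}+O(\langle j\rangle^2r^{-6}).$$

Let $g(t,s)$ be supported in $\mathcal D$, and let $w$ be the forward solution of $\mathsf Pw=g$. For a weight $\mathsf w$, we write $w=\mathcal O(\mathsf w)$ if, for all $i$,
$$|\partial_t^iw|\le C_i\langle j\rangle^{k}\,\mathsf w\,\max_{i'\le i+k}\sup y_p^{-1}|\partial_t^{i'}g|\quad\text{on }\mathcal D,$$
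with $k$ independent of $i$, $j$ and $g$. When $j=1$ we also allow $\partial_sg$ on the right. Time derivatives commute with $\mathsf P$ and preserve the orthogonality conditions, so they need no separate treatment.

**Lemma 5.1.** *Let $0\le\gamma\le p$ and $\gamma\ne1$. If $w=\mathcal O(r^2\langle\tau\rangle^{-\gamma})$, then*
$$w=\mathcal O\big(\langle\tau\rangle^{-\gamma}+\min(r,\langle\tau\rangle)\langle\tau\rangle^{-p}\big),\qquad Kw=\mathcal O\big(r^{-2}\langle\tau\rangle^{-\gamma}+\langle t\rangle^{-2}\langle\tau\rangle^{2-p}\big).$$

*Proof.* On compact sets in $s$, the equation bounds $\partial_s^2w$, and hence $\partial_sw$, by $\mathcal O(\langle\tau\rangle^{-\gamma})$.

Let $\zeta(s)$ be a cutoff to one end, supported in $\varrho\ge1$. Then $\zeta w$ solves the flat equation of Lemma A.1 with source $f=\zeta g+f_1$, where
$$f_1=\big(V-j(j+1)\varrho^{-2}\big)\zeta w+[\partial_s^2,\zeta]w=\mathcal O(r^{-4}\langle\tau\rangle^{-\gamma}).$$
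Use the coordinates $u=t-\varrho$ and $v=t+\varrho$, and note that $u-\tau$ is bounded. We claim that, for $v'\ge u$,
$$I(u,v'):=\int_{-\infty}^u|f(u',v')|\,du'=\mathcal O\big(\langle v'\rangle^{-p}+\langle u\rangle^{-\gamma}\langle v'-u\rangle^{-3}\big).\tag{5.1}$$

The term $\zeta g$ contributes $\langle v'\rangle^{-p}$, as in (2.2). The part of $f_1$ with $u'\ge u/2$ contributes the second term of (5.1). In the part with $u'\le u/2$ we have $r\simeq\langle v'\rangle$, and there are two cases.

- If $\gamma<1$, this part contributes $\langle v'\rangle^{-4}\langle u\rangle^{1-\gamma}$, which is bounded by the second term.
- If $\gamma>1$, it contributes $\langle v'\rangle^{-4}$. This proves (5.1) with $\min(p,4)$ in place of $p$, and Lemma A.1 gives $w=\mathcal O(\langle\tau\rangle^{-\min(\gamma,2)})$. Then $f_1=\mathcal O(r^{-6}\langle\tau\rangle^{-\min(\gamma,2)})$, and the contribution improves to $\langle v'\rangle^{-6}$.

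This proves (5.1). It follows that, for $i=0,1$,
$$\int_u^v(v'-u)^iI\,dv'=\mathcal O\big(\min(r,\langle u\rangle)^{i+1}\langle u\rangle^{-p}+\langle u\rangle^{-\gamma}\big).$$
We conclude by Lemma A.1, using $K=\pm2\partial_v+O(r^{-2})\partial_t$ and $\min(r,\langle\tau\rangle)\simeq r\langle\tau\rangle/\langle t\rangle$. ∎

**Lemma 5.2.** *Let $\mathsf P\ne P_1$. If $\mathsf P=P_0$, assume that $\int gz_0=0$. Then $w=\mathcal O(r^2\langle\tau\rangle^{3/4-p})$.*

*Proof.* For $P_0$, the right side of (2.6) vanishes for $t<0$ by the assumption. It therefore equals $\langle w,\varphi\rangle$, which is thus bounded. So Lemma 2.2 applies in all cases.

The identity $(\partial_t^2+\partial_s^2)w=2\partial_t^2w+Vw+g$ and interior elliptic estimates on unit discs convert the $L^2$ bounds of Lemma 2.2 into pointwise bounds. This gives $w=\mathcal O(r^2)$.

Now suppose $w=\mathcal O(r^2\langle\tau\rangle^{-\gamma})$, with $\gamma$ as in Lemma 5.1. Let $\chi_T=\chi(\tau/T)$, where $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. By (2.3) and Lemma 5.1,
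$$[\mathsf P,\chi_T]w=\mathcal O\big(T^{-1-\gamma}r^{-2}+T^{1-p}(T+r)^{-2}\big),$$
and this term is supported in $T/2\le\tau\le T$.

The $L^2$ norm of this commutator with weight $r^{(1+\alpha)/2}$ is at most $T^{-\gamma-1/2}+T^{-p+(1+\alpha)/2}$. The same norm of $\chi_Ty_p$ is at most $T^{-p+\alpha/2}$. Apply Lemma 2.2 to the time derivatives of $\chi_Tw$, and pass to pointwise bounds as before. This replaces $\gamma$ by $\min(\gamma+\frac12,\,p-\frac34)$. Finitely many steps of size $\frac25$ avoid $\gamma=1$ and finish the proof. ∎

For $j=1$, fix $\rho\in C_c^\infty(-1,1)$ with $\int\rho\,r^{-1}ds=1$, and put $\xi(t)=\int w\rho\,ds$.

**Lemma 5.3.** *Let $\mathsf P=P_1$ and $p\le4$, and assume that $\int g/r=\int tg/r=0$. Then $w=\mathcal O(r\langle\tau\rangle^{1-p})$, and $w=\xi/r+O(\langle t\rangle^{3/4-p})$ on compact sets in $s$. Moreover,*
$$\xi(T)=\int_{t+h>T}g\,\frac{a_0+(T-t)/(2S)}{r}-\int_{t+h\le T}g(t,s)\,\tilde W(T-t,s).\tag{5.2}$$
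*Here $a_0$ and $\tilde W$ are independent of $g$. They satisfy $|\tilde W|\lesssim\langle\tau\rangle^{-3}$ on $\mathcal D$, and $t^3\tilde W\to0$ as $t\to\infty$ for each fixed $s$.*

*Proof.* Let $W$ solve $P_1W=0$ for $t\ge0$, with data $(0,\rho)$. It is supported in $\mathcal D$. Duhamel's formula gives
$$\xi(T)=-\int_{t+h\le T}g(t,s)\,W(T-t,s).$$

Let $\chi$ be as in the previous proof. By (2.4), $D(\chi(t)W)$ solves an equation for $\tilde P$ with a smooth, compactly supported source. Lemmas 5.2 and 5.1 with $p=6$ give
$$|DW|+|\partial_sDW|\lesssim\langle\tau\rangle^{-21/4}+\min(r,\langle\tau\rangle)\langle\tau\rangle^{-6}.$$
The same bound holds for $W_{tt}=-D^*DW$. Define $\tilde W(t,s)=\int_t^\infty(t'-t)W_{tt}(t',s)\,dt'$. Then
$$|\tilde W|\lesssim\langle\tau\rangle^{-13/4}+\min(r,\langle\tau\rangle)\langle\tau\rangle^{-4},\qquad|\tilde W_t|\lesssim\langle\tau\rangle^{-4}.$$

On $\mathcal D$, the difference $W-\tilde W$ is affine in $t$. Since $\partial_s(rW)=rDW\to0$ locally, this difference equals $(a_0+a_1t)/r$ for constants $a_0,a_1$. The quantity $\int W_t\,r^{-1}ds=1$ is conserved. Letting $t\to\infty$ in it gives $a_1\int r^{-2}ds=1$, that is, $a_1=1/(2S)$. The orthogonality conditions now turn Duhamel's formula into (5.2).

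By (2.2),
$$\xi(T)=\mathcal O\Big(\int_T^\infty\langle\sigma\rangle^{-p}d\sigma+\int_0^T\langle\sigma\rangle^{-p}\langle T-\sigma\rangle^{-3}d\sigma\Big)=\mathcal O(\langle T\rangle^{1-p}).$$
Finally, $\tilde PDw=Dg$. Lemmas 5.2 and 5.1 give $Dw=\mathcal O(\langle\tau\rangle^{1-p})$, and $Dw=\mathcal O(\langle t\rangle^{3/4-p})$ on compact sets in $s$. The remaining claims follow from
$$rw(t,s)=w(t,0)+\int_0^s rDw\,ds',$$
because $\tau$ increases as $|s|$ decreases at fixed $t$. ∎

*Proof of Proposition 4.1.* Replace $g$ by $g-\sum c_i(g)\eta_i$ and expand in spherical harmonics. By Lemmas 5.2 and 5.3, every mode satisfies the hypothesis of Lemma 5.1 with $\gamma=p-1$. Hence every mode obeys
$$w=\mathcal O(\langle\tau\rangle^{1-p}),\qquad Kw=\mathcal O(r^{-2}m_p).$$
The constants are polynomial in $j$. So the modes can be summed, with any number of $\partial_t$ and $\Omega$ derivatives, at the cost of a fixed number of angular derivatives of $g$.

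For further $K$-derivatives, solve (2.3) for $K^2w$. By (2.1), every resulting term is bounded by $r^{-2}m_p$. Differentiating this identity gives the same bound for $\partial^kKw$, by induction on the number of factors $K$. The bound on $Z^{\le2}w$ follows. ∎

## 6. Tame estimates for the linearized operator

*Proof of Proposition 4.2.* Suppose first that $g\in Y$ solves the equation, and let $w=Gg$. Then
$$g=f+Bw,\qquad(P-B)w=f-\sum_ic_i(g)\eta_i .$$

**Step 1: gain of decay.** Proposition 4.1, (2.1) and the product estimate give
$$\|\langle t\rangle^{1/2}Bw\|_k\lesssim\|\beta\|_0\|g\|_{k+k_0}+\|\beta\|_k\|g\|_{k_0}.\tag{6.1}$$

**Step 2: energy estimates.** Put
$$\Xi_k=\|f\|_k+(1+\|\beta\|_{k+1})(\|f\|_0+\|g\|_{k_0}).$$
Since $\|\beta\|_1\le1$, interpolation gives
$$\|\beta\|_i\,\Xi_{k+1-i}\lesssim\Xi_k\qquad(1\le i\le k+1).\tag{6.2}$$

Let $\nabla=(\partial_t,\partial_s,r^{-1}\Omega)$ and $\Gamma\in\{\partial_t,\Omega\}$. Each $Z$ is $r$ times a bounded combination of the $\nabla$. So the coefficients of $B$ with respect to $\nabla$ are $O(r^{-2}m_{7/2})=O(\langle t\rangle^{-2})$, and the zeroth order coefficient has an additional factor $r^{-2}$.

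Divide the equation by the coefficient of $\partial_s^2$. It becomes
$$Pw=\tilde Bw+\tilde f,\tag{6.3}$$
where $\tilde B$ obeys the same bounds and contains no $\partial_s^2$. Each second order term of $\tilde B$ therefore has the form $\nabla\partial_t$ or $\nabla r^{-1}\Omega$.

Set
$$\mathsf E_k(t)=\sum_{|\kappa|\le k}\big(\|\nabla\Gamma^\kappa w(t)\|_{L^2}+\|r^{-1}\Gamma^\kappa w(t)\|_{L^2}\big).$$
Commute (6.3) with $\Gamma^\kappa$, which commutes with $P$, and multiply by $\partial_t\Gamma^\kappa w$. By Hardy's inequality, the resulting energy controls $\mathsf E_k$ up to the terms $\|r^{-3}\Gamma^\kappa w\|_{L^2}$.

For $|\kappa|\ge1$ these terms are bounded by $\mathsf E_{k-1}$. For $\kappa=0$ they are bounded by $\|g\|_{k_0}$, by Proposition 4.1. Also $\|y_{7/2}(t)\|_{L^2_s}\lesssim\langle t\rangle^{-3}$. Hence, with $\mathsf E_{-1}=0$,
$$\mathsf E_k(t)\lesssim\Xi_k+\sup\mathsf E_{k-1}+\int_0^t\langle t'\rangle^{-2}\Big(\mathsf E_k+\sum_{i=2}^k\|\beta\|_i\mathsf E_{k+1-i}\Big)dt'.$$
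Gronwall's inequality, (6.2) and induction on $k$ give $\sup_t\mathsf E_k\lesssim\Xi_k$.

Equation (6.3) expresses $\partial_s^2w$ through terms with at most one $\partial_s$. Using it once, and then Sobolev embedding, we bound $\Gamma^\kappa w$ and $\partial_s\Gamma^\kappa w$ pointwise. Using it repeatedly, with (6.2), we obtain $|\partial^kw|\lesssim r\,\Xi_{k+3}$.

It follows that $|\partial^kZ^{\le2}w|\lesssim r^3\,\Xi_{k+5}$. Since $r^{-1}m_{7/2}\lesssim\langle t\rangle^{5/2}y_{7/2}$,
$$\|\langle t\rangle^{-5/2}Bw\|_k\lesssim\|\beta\|_0\,\Xi_{k+5}+\|\beta\|_k\,\Xi_5 .\tag{6.4}$$

**Step 3: interpolation.** Interpolation on unit balls gives
$$\|Bw\|_{k+k_0}\lesssim\|\langle t\rangle^{1/2}Bw\|_k^{5/6}\,\|\langle t\rangle^{-5/2}Bw\|_{k+6k_0}^{1/6}.$$
By (6.1) and (6.4), for every $\theta>0$,
$$\begin{aligned}\|g\|_{k+k_0}\le{}&\|f\|_{k+k_0}+C_k\theta\big(\|\beta\|_0\|g\|_{k+k_0}+\|\beta\|_k\|g\|_{k_0}\big)\\&+C_{k,\theta}\big(\|\beta\|_0\,\Xi_{k+6k_0+5}+\|\beta\|_{k+6k_0}\,\Xi_5\big).\end{aligned}$$
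Let $k_1=6k_0+6$. For $k=0$ and $\theta=1$, every occurrence of $g$ on the right carries a factor at most $\|\beta\|_{k_1}$. Hence $\|g\|_{k_0}\lesssim\|f\|_{k_1}$. For general $k$, choose $\theta$ small depending on $k$. This proves the tame estimate, and with it uniqueness.

**Step 4: existence.** Let $B_T$ be $B$ multiplied by a smooth cutoff to $t\lesssim T$. The estimates above hold uniformly in $T\ge1$.

Extend the coefficients of $B_T$ to $\tau<0$, keeping them small. The level sets of $t$ are spacelike for $P-B_T$. So are those of $\tau$, because the symbol of $P-B_T$ at $d\tau$ has size $1-h'^2+O(r^{-4}\|\beta\|_0)$. Hence, for $\mathbf c\in\mathbb R^7$, the forward solution $w_{\mathbf c}$ of
$$(P-B_T)w=f-\sum_i\mathbf c_i\eta_i$$
exists and is supported in $\mathcal D$. The function $B_Tw_{\mathbf c}$ has compact support, so $g_{\mathbf c}=f+B_Tw_{\mathbf c}\in Y$.

If $\mathbf c=c(g_{\mathbf c})$, then $w_{\mathbf c}=Gg_{\mathbf c}$ and $g_{\mathbf c}-B_TGg_{\mathbf c}=f$. The condition $\mathbf c=c(g_{\mathbf c})$ is an affine equation in $\mathbb R^7$. For $f=0$ it has only the zero solution, by Step 3. It is therefore always solvable.

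Finally, let $T\to\infty$. The solutions are bounded in $Y$, so a subsequence converges in $C^\infty_{\rm loc}$ to some $g\in Y$. The functionals $c_i$ converge by dominated convergence. Thus $g-BGg=f$. ∎

## 7. Late time tails

*Proof of Theorem 1.2(2).* Let $g$ be as in (4.1) and $w=Gg$. Then $c(g)=0$ and $r\psi=A+w$. Proposition 4.1 with $p=4$ and Lemma 2.1 give
$$|g|\lesssim r^{-4}m_4^2=r^{-2}\langle t\rangle^{-2}\langle\tau\rangle^{-4}.\tag{7.1}$$

**Step 1: the source at null infinity.** Since $\partial^kKw=O(r^{-2})$, the limits $\Psi_\pm$ exist, together with all their $u$ and $\omega$ derivatives. These derivatives are $O(u^{-3})$ as $u\to\infty$. Also $\partial_u\Psi_\pm=0$ for $u$ sufficiently negative.

Apply $K$ to the equation $Pw=g$ in the form (2.3). For bounded $\tau$ this gives
$$(\partial_s-h'\partial_t)K^2w=O(r^{-3}).$$
Integrating from $\tau=0$ along the level sets of $t+h$, we get $K^2w=O(r^{-3})$. So all entries of $Z^{\le2}(A+w)$ that contain $rK$ tend to zero at null infinity.

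By Lemmas 2.1 and 3.1, $r^4g$ converges there to
$$\mathcal G_\pm=4(1+\Psi_\pm)(\partial_u\Psi_\pm)^2+(2\Psi_\pm+\Psi_\pm^2)\partial_u^2\Psi_\pm+\partial_u^2A|_{1/r=0}.$$
The last term integrates to zero in $u$. Integrating the middle term by parts,
$$\int\mathcal G_\pm\,du=2\int(1+\Psi_\pm)(\partial_u\Psi_\pm)^2du.\tag{7.2}$$

**Step 2: the tail near the neck.** By Lemmas 5.2 and 5.3, on compact sets,
$$w=r^{-1}\sum_i\xi_i(t)\omega^i+O(t^{-13/4}).$$
Here $\xi_i$ is given by (5.2), with $g$ replaced by $g_i=\frac3{4\pi}\int g\,\omega^id\omega$.

The second integral in (5.2) is $o(T^{-3})$. Indeed, the region $t+h\ge T/2$ contributes $O(T^{-4})$ by (2.2). In the rest, $T^3\tilde W(T-t,s)$ is bounded and tends to zero pointwise, while $g$ is integrable.

In the first integral, the region $\tau\ge t/2$ contributes $O(T^{-4})$ by (7.1). In the remaining region $r\simeq t\gtrsim T$. There we use the variables $\tau$ and $x=|s|/T$. The condition $t+h>T$ becomes $x>\frac12$ in the limit, and (7.1) provides the majorant $x^{-4}\langle\tau\rangle^{-4}$. Therefore
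$$T^3\xi_i(T)\to\frac1{2S}\int_{1/2}^\infty\frac{1-x}{x^5}\,dx\cdot\frac3{4\pi}\sum_\pm\int\mathcal G_\pm\,\omega^i\,du\,d\omega .$$
The $x$-integral equals $\frac43$. By (7.2) the limit is $\Pi^i/(\pi S)$, which is the first formula in (1.2).

**Step 3: the tail at null infinity.** Apply (A.1) with $j=0$ to the spherical mean of $\zeta w$, and let $v\to\infty$. For large $u$,
$$\int\Psi_\pm(u,\omega)\,d\omega=-\frac14\int_u^\infty\!\!\int_{-\infty}^u\!\int(\zeta g+f_1)\,d\omega\,du'\,dv'.$$
By the proof of Lemma 5.1 with $\gamma=\frac{13}4$, the term $f_1$ contributes $O(u^{-13/4})$. By (7.1), the part of $g$ with $u'\ge u/2$ contributes $O(u^{-5})$.

In the rest, put $v'=ux$, so that $r/u\to x/2$ for fixed $u'$. Dominated convergence and (7.2) give
$$u^3\int\Psi_\pm\,d\omega\to-\frac14\int_1^\infty\frac{16}{x^4}\,dx\cdot2E_\pm=-\frac83E_\pm .$$
Since $|\Psi_\pm|<1$ and $\Psi_\pm\to0$ as $u\to\infty$, we have $E_\pm>0$ unless $\Psi_\pm\equiv0$.

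**Step 4: genericity.** The function $\Pi$ is smooth on $\mathscr B$. For $\dot d\in\ker\mathsf a$,
$$\tfrac12\partial_{\dot d}^2\Pi^1(0)=\sum_\pm\int|\partial_u\dot\Psi_\pm|^2\omega^1\,du\,d\omega,$$
where $\dot\Psi_\pm$ are the radiation fields of the linear solution $\dot w$ of Section 4.

Let $\mathsf L_j$ be the Legendre polynomials, and put $\mathsf Y=\mathsf L_2(\omega^1)+\mathsf L_3(\omega^1)$. Then $\int\mathsf Y^2\omega^1d\omega>0$. Take $f\in C_c^\infty(-R,R)$ with $\|f'\|_{L^2}=1$ and $\|f\|_{L^2}$ small, and put $\dot d=r^{-1}(f,-f')\mathsf Y$. Then $\dot q=0$, because the first harmonics of $\dot w$ must decay.

The function $f(s-t)\mathsf Y$ has the same data as $\dot w$, and
$$\|P(f(s-t)\mathsf Y)\|_{L^1_tL^2_{s,\omega}}\lesssim\|f\|_{L^2}.$$
The energy of $P_j$ is positive for $j\ge2$. So the difference of the two functions has energy norm $O(\|f\|_{L^2})$ for all time. By Fatou's lemma, the same bound holds in $L^2$ for the $u$-derivatives of its radiation fields. Hence
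$$\tfrac12\partial_{\dot d}^2\Pi^1(0)=\int\mathsf Y^2\omega^1d\omega+O(\|f\|_{L^2})>0 .$$

By continuity, $\partial_{\dot d}^2\Pi^1>0$ throughout $\mathscr B$ once $M$ is large and $\epsilon$ is small. So $\Pi^1$ has at most two zeros on each line in $\mathscr B$ parallel to $\dot d$. The open set $\{\Pi\ne0\}$ is therefore dense. ∎

## 8. Ejection

*Proof of Theorem 1.2(3).* We work in the frame $q(d)$. Let $\psi$ be the solution from part (1), and let $\psi+\phi$ be the solution with data $d+b\mathbf e$. Put $\vec\phi=(\phi,\partial_t\phi)$ and $a(t)=\mathsf a(\vec\phi(t))$. In this section, $\|\cdot\|_k$ is the norm of $H^k\times H^{k-1}$ on $\underline{\mathcal C}$.

The smooth dependence in Section 3 gives
$$\|\vec\phi(0)-(b-b_0)\mathbf e\|_5\lesssim\epsilon|b-b_0|.$$
Hence $a(0)=(1+O(\epsilon))(b-b_0)$ and $\|\vec\phi(0)\|_5\lesssim|a(0)|$.

As long as $\kappa=\epsilon+\|\vec\phi\|_5$ is small, the solution continues and satisfies
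$$\partial_t^2\phi-(\Delta+6r^{-6})\phi=\mathcal R=\mathsf g^{ik}\nabla_i\nabla_k\phi+\mathsf g^i\nabla_i\partial_t\phi+\mathcal R_0 .$$
Here $\nabla$ is the covariant derivative on $\underline{\mathcal C}$. The coefficients $\mathsf g$ depend on at most one derivative of $\psi+\phi$ and are $O(\kappa)$ in $C^1$. The remainder satisfies $\|\mathcal R_0\|_{H^4}\lesssim\kappa\|\vec\phi\|_5$.

Commute with $(1-\Delta)^2$, and treat the potential and the added mass term as sources. The standard quasilinear energy estimate gives a quantity $\mathcal I\simeq\|\vec\phi\|_5$ with
$$\mathcal I'\le C\kappa\mathcal I+C\|\phi\|_{H^4}\le\tfrac\mu2\mathcal I+C\|\phi\|_{L^2}.\tag{8.1}$$
The last step uses interpolation.

Make the bootstrap assumptions $\|\vec\phi\|_5\le C_*|a|$ and $|a|\le\delta_1$. The constants are chosen in the order $C_*\gg1$, then $\delta_1\ll C_*^{-2}$, then $\epsilon\le\delta_1^2$. Let $\bar\kappa=\epsilon+C_*\delta_1$, so that $\kappa\le\bar\kappa$. We have
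$$a'=\mu a+\langle\mathcal R,\varphi_\mu\rangle=(\mu+O(C_*\bar\kappa))a .$$
So $a$ keeps its sign, and grows at an exponential rate between $\frac34\mu$ and $\frac54\mu$.

Write $\vec\phi=\frac a{2\mu}(\varphi_\mu,\mu\varphi_\mu)+\vec\phi^{\,\flat}$. On $\ker\mathsf a$, the forward linear flow has norm $O(\langle t\rangle)$ in $H^1\times L^2$, by the spectral theorem. Duhamel's formula gives
$$\|\vec\phi^{\,\flat}(t)\|_1\lesssim e^{\mu t/2}|a(0)|+C_*\bar\kappa|a(t)|\le|a(0)|^{1/3}|a(t)|^{2/3}+C_*\bar\kappa|a(t)|.\tag{8.2}$$
Thus $\|\phi\|_{L^2}\lesssim|a|$. Then (8.1) gives $\|\vec\phi\|_5\le C|a|$, with $C$ independent of $C_*$. This closes the bootstrap up to the time $T_1\simeq\log(1/|b-b_0|)$ at which $|a|=\delta_1$.

At that time, interpolate between (8.2) and the $H^5$ bound. This shows that $\|\phi^\flat\|_{L^\infty}/\delta_1$ is as small as we wish when $\delta_1$ is small. The waist is the set $\{s=0\}$, and its radius in the direction $\omega$ is
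$$1+(\psi+\phi)(T_1,0,\omega)=1+\operatorname{sgn}(b-b_0)\,\frac{\delta_1\varphi_\mu(0)}{2\mu}+o(\delta_1).$$

Choose a time slice of the original frame that meets $\{s=0\}$ within $T_1-C\epsilon\le t\le T_1$. Passing to this slice changes the diameter by $O(\epsilon)$. The claim follows with $\delta=\delta_1\varphi_\mu(0)/(2\mu)$. ∎

## Appendix A. Minkowski computations

### A.1. Proof of Lemma 2.1

On compact sets the claim is immediate, since the mean curvature is a smooth function of the 2-jet. For large $r$, the graph is $|X^4|=U(t,X')$, where
$$U=S-\Theta/r,\qquad\Theta=r(S-Q)+w/|r'|=1+w+O(r^{-4}).$$
Denote Minkowski contractions by a dot, and put $\Upsilon=\partial U\cdot\partial U$. The mean curvature formula for graphs reads
$$\mathcal E(w)=(1+\Upsilon)^{-1/2}\Big(P_{\rm flat}\Theta+\frac{r\,\partial U\cdot\partial\Upsilon}{2(1+\Upsilon)}\Big).$$

Let $L=\partial_t+\partial_r$. Then $rL=rK/r'+O(r^{-1})\partial_t$, and
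$$\partial f\cdot\partial g=-f_tLg-g_tLf+Lf\,Lg+r^{-2}\nabla_\omega f\cdot\nabla_\omega g,\qquad P_{\rm flat}=-2\partial_tL+L^2+r^{-2}\Delta_\omega .$$
Each contraction therefore gains a factor $r^{-1}$. So $r^3\Upsilon$, $r^5\partial U\cdot\partial\Upsilon$ and $rP_{\rm flat}\Theta$ are polynomials in $Z^{\le2}w$, with coefficients smooth in $(1/r,\omega)$.

It follows that $r^4(\mathcal E(w)-P_{\rm flat}\Theta)$ is smooth in $(1/r,\omega,Z^{\le2}w)$. Since $P_{\rm flat}\Theta$ is affine in $w$, the function $-n$ is this expression minus its first order Taylor polynomial.

At $1/r=0$, with the entries containing $rK$ set to zero,
$$rP_{\rm flat}\Theta=0,\qquad r^3\Upsilon=2\Theta\Theta_t,\qquad\tfrac12r^5\,\partial U\cdot\partial\Upsilon=-4\Theta\Theta_t^2-\Theta^2\Theta_{tt}.$$
Substituting $\Theta=1+w$ gives the stated formula. ∎

### A.2. The flat fundamental solution

**Lemma A.1.** *Let $w(t,\varrho)$ be smooth, vanish near $\varrho=0$ and for $t<0$, and solve*
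$$\big(-\partial_t^2+\partial_\varrho^2-j(j+1)\varrho^{-2}\big)w=f .$$
*With $u=t-\varrho$, $v=t+\varrho$ and $I(u,v')=\int_{-\infty}^u|f(u',v')|\,du'$,*
$$|w|\le\int_u^vI\,dv',\qquad|\partial_vw|\le I(u,v)+\frac{j(j+1)}{(v-u)^2}\int_u^v(v'-u)I\,dv'.$$

*Proof.* Multiply $w/\varrho$ by a spherical harmonic of degree $j$. Kirchhoff's formula in $\mathbb R^{1+3}$ and the Funk–Hecke formula give
$$w(u,v)=-\frac14\int_u^v\!\!\int_{-\infty}^u\mathsf L_j(\vartheta)f(u',v')\,du'dv',\qquad\vartheta=1-\frac{2(u-u')(v-v')}{(v-u)(v'-u')}\in[-1,1].\tag{A.1}$$
On $[-1,1]$ we have $|\mathsf L_j|\le1$ and $|\mathsf L_j'|\le j(j+1)/2$. Moreover,
$$|\partial_v\vartheta|=\frac{2(u-u')(v'-u)}{(v'-u')(v-u)^2}\le\frac{2(v'-u)}{(v-u)^2}.$$
Both estimates follow from (A.1) and its $v$-derivative. ∎
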